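# On Equiresolution, Blow-Analytic Triviality and Stratification of Hilbert Schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Encinas, Nobile and Villamayor proved that a family of ideals in characteristic zero is resolved simultaneously by a good algorithm exactly when a numerical invariant of its members is constant. The members of such a family need not be homeomorphic. We construct an algorithm for which the numerical condition, now the constancy of the degrees of successive discriminants, gives much more. The simultaneous principalization is real analytically trivial, and the trivialization descends to a topological trivialization of the family itself. The singularities need not be isolated. Consequently the Hilbert schemes of a smooth complex projective variety are stratified into such families, and real polynomial germs of bounded degree have finitely many blow-analytic types. For ideals on projective space, the numerical criterion and the stratification also hold in positive and mixed characteristic, above a bound polynomial in the degree.

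## INTRODUCTION

For a family of plane curves three properties are equivalent: certain numerical invariants are constant, the members can be resolved simultaneously, and the topological type is constant. Encinas, Nobile and Villamayor [7, Theorem 2.3] extended the equivalence of the first two to all dimensions, in characteristic zero and relative to a fixed algorithm. They deduced a stratification of Hilbert schemes into equisolvable families. Nobile [14] later treated non-reduced parameter spaces, and Abramovich, Temkin and Włodarczyk [3] treated degenerating families.

The third property is lost in this theory. We give in 2.4 a projective family of surfaces which is equisolvable in the sense of [7] and whose members are not homeomorphic. A simultaneous resolution can always be trivialized, but the trivialization need not respect the fibers of the resolution map.

Kuo [11] overcame this difficulty for isolated singularities, and so proved his finiteness theorem for blow-analytic equivalence. Koike [10] obtained results for real algebraic sets of small dimension. Whether equiresolution can produce topological trivializations in general is listed as an open problem in [15].

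The closest earlier work concerns Zariski equisingular families, which are defined by successive discriminants. Such families are topologically trivial by Varchenko [17], and arc-analytically trivial by Parusiński and Păunescu [16]. Following a strategy of Lipman [12], Villamayor [18] proved a form of equiresolution for generic projections. The trivializations and the resolution in these works are constructed independently of each other.

Here we obtain them together. Our main theorem, 2.3, replaces the invariant of [7] by $m$ integers, for families in $\mathbf P^m$. Their constancy is equivalent to equiresolution of the discriminants, and to constancy of their topological types. It yields a simultaneous principalization with a real analytic trivialization that descends to the original family. We deduce a stratification of Hilbert schemes with this property (4.2), and Kuo's finiteness theorem for polynomial germs with arbitrary singularities (4.4). On $\mathbf P^m$ the algebraic statements hold whenever the residue characteristics are zero or exceed $d^{2^{m-1}}$, where $d$ is the total degree of the equations. The explicit bounds of [5] concern a single ideal.

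These gains have a price. Our algorithm depends on coordinates and uses weighted blowings-up, so it is not a good algorithm in the sense of [7]. An example of Luengo (see [12, §4]) shows that smooth centers do not suffice for Zariski equisingular families. Also, we do not determine the best bound on the characteristic: its exponent lies between $m$ and $2^{m-1}$ (4.3).

Several ingredients are borrowed. The use of discriminants is Jung's method (compare [6]). Weighted blowings-up come from [2] and [13], their description by torus actions from [19], and centers aligned with a foliation from [1]. The vector fields of chapter 7 imitate the controlled fields of Thom and Mather. The new point is to order the centers, and choose their weights, so that coordinates along a center are never disturbed by later blowings-up.

Chapter 1 contains the definitions and states the existence theorem for our algorithm. The main theorem is stated in chapter 2 and proved in chapter 3, and chapter 4 gives the applications. The last three chapters prove the existence theorem.

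## 1. SIMULTANEOUS PRINCIPALIZATIONS AND TOWERS.

**(1.1)** Unless otherwise stated, $T$ is a connected regular noetherian scheme, as in [7, 2.3]. We fix $m\ge1$, put $n=m+1$, and write $z_1,\dots,z_n$ for the coordinates of $\mathbf P^m$.

**(1.2) Definition.** Let $W\to T$ be smooth and projective, and let $I$ be an ideal on $W$. A *simultaneous principalization* of $I$ is a projective morphism $\Pi:W'\to W$, with $W'$ smooth over $T$, such that:

(i) $I\mathcal O_{W'}$ is invertible, and its zero set $E$ has simple normal crossings relative to $T$;

(ii) $\Pi$ maps $W'-E$ isomorphically onto $W-V(I)$.

**(1.3) Definition.** Let $T$ be a smooth complex variety. We call $\Pi$ *trivial* if each $t\in T(\mathbf C)$ has a neighborhood $N$ over which there are a real analytic isomorphism $\Phi$ preserving $E$ and a homeomorphism $\Psi$,
$$\Phi:W'_t\times N\to W'|_N,\qquad \Psi:W_t\times N\to W|_N,$$
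with $\Pi\circ\Phi=\Psi\circ(\Pi_t\times\mathrm{id})$. In particular $\Psi$ trivializes the pair $(W,V(I))$.

**(1.4) Definition.** Let $S$ be either $T$, in which case we put $u=1$, or an open subset of $T\times\mathbf A^1$, with coordinate $u$ on $\mathbf A^1$. The second case is needed only in 4.4.

A *tower* over $S$ is a sequence of forms $f_k\in\mathcal O(S)[z_k,\dots,z_n]$, $1\le k\le n$, with $f_n=z_n$, such that:

(i) $f_k$ is *monic*, meaning that the coefficient of $z_k^{\deg f_k}$ is $1$;

(ii) for $k<n$, the discriminant of $f_k$ in $z_k$ divides a power of $uf_{k+1}$;

(iii) all degrees are at most an integer $D$ such that $D!$ is invertible on $T$.

We allow $f_k=1$. An ideal on $\mathbf P^m_S$ is *subordinate* if it is generated by a set of forms, each dividing a power of $f_1$.

**(1.5) Theorem.** *Fix a tower over $T$ and a nonzero subordinate ideal $I$.*

*(a) The ideal $I$ has a simultaneous principalization on $\mathbf P^m_T$.*

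*(b) Let $T$ be a smooth complex variety. Let $W$ be $\mathbf P^m_T$, or a subscheme defined by a subordinate ideal and smooth of pure dimension over $T$. If $I$ vanishes on no component of a fiber of $W$, then $I\mathcal O_W$ has a trivial simultaneous principalization.*

**(1.6)** The proof, given in chapters 5 to 7, uses three known results.

(a) *Abhyankar's lemma* [9, XIII, §5], in the following form. Let $A$ be a strictly henselian regular local ring, and let $s_1,\dots,s_r$ be part of a regular system of parameters. Let $P\in A[y]$ be monic, with $(\deg P)!$ invertible, and suppose its discriminant is a unit times a monomial in the $s_i$. Then $P$ splits after adjoining roots of the $s_i$ of invertible order. The differences of its roots divide the discriminant, so they are units times monomials.

(b) Finitely many monomial ideals on a simple normal crossings pair become invertible after blowing up, repeatedly, intersections of two boundary divisors [8].

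(c) *Destackification* [4, Theorem 1.2]. Let $\mathcal X$ be a stack smooth and of finite type over $T$, with a relative simple normal crossings divisor. Assume that it has finite inertia and diagonalizable stabilizers, which are generically trivial on each fiber. There is a sequence $\mathcal X'\to\mathcal X$ of smooth blowings-up and root constructions with the following properties. The coarse space of $\mathcal X'$ is smooth over $T$, its boundary has relative simple normal crossings, and $\mathcal X'$ is a root stack over it. The sequence commutes with every base change of $T$ and with smooth stabilizer-preserving morphisms. In particular it does not modify an open subscheme disjoint from the divisor.

## 2. THREE CONDITIONS AND STATEMENT OF THE MAIN THEOREM.

**(2.1)** A *presented family of degree $d$* is a list of forms $g_1,\dots,g_q\in\mathcal O(T)[z_1,\dots,z_n]$ whose product $f$ has degree $d\ge1$ and is nonzero on every fiber. We assume that every residue characteristic is zero or greater than
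$$D=d^{2^{m-1}}.$$
An ideal *belongs* to the family if it is generated by some of the $g_i$.

For a geometric point $t$, let $X_1(t)\subset\mathbf P^m$ be the reduced hypersurface $f_t=0$. Suppose that $X_k(t)\subset\mathbf P^{n-k}$, in the coordinates $z_k,\dots,z_n$, misses $(1:0:\dots:0)$. We then let $X_{k+1}(t)$ be the reduced zero set of the discriminant, in $z_k$, of its reduced equation. Since $\deg X_k(t)\le d^{2^{k-1}}$, these discriminants are nonzero for $k\le m$.

We say that $t$ is *in general position* if each of $X_1(t),\dots,X_m(t)$ misses its center of projection. For a given $t$ this is achieved by a linear change of coordinates. We set
$$\tau(t)=(\deg X_1(t),\dots,\deg X_m(t)).$$

**(2.2)** Suppose that all geometric points of $T$ are in general position.

**Condition $\tau$.** The function $\tau$ is constant.

**Condition (ER).** For each $k$, some ideal on $\mathbf P^{n-k}_T$ whose zero set has fibers $X_k(t)$ admits a simultaneous principalization.

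**Condition (TT)**, for a complex variety $T$. For each $k$, the homeomorphism type of the pair $(\mathbf P^{n-k},X_k(t))$ is independent of $t\in T(\mathbf C)$.

None of these conditions refers to an algorithm.

**(2.3) Theorem.** *Consider a presented family over $T$ with all geometric points in general position.*

*(a) Conditions $\tau$ and (ER) are equivalent. When they hold, every nonzero ideal $I$ belonging to the family has a simultaneous principalization on $\mathbf P^m_T$.*

*(b) If $T$ is a smooth complex variety, they are also equivalent to (TT). Assume they hold. Let $W$ be $\mathbf P^m_T$, or a subscheme smooth of pure dimension over $T$ whose ideal belongs to the family. If $I$ belongs to the family and vanishes on no component of a fiber of $W$, then $I\mathcal O_W$ has a trivial simultaneous principalization.*

**(2.4) Example.** Equisolvability in the sense of [7] does not imply topological triviality. For $t^2\ne-1$, let $X_t\subset\mathbf P^1\times\mathbf P^2$ be the surface
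$$v_0(x^3y+txy^3)+v_1(x^4+y^4)=0.$$
It has multiplicity $4$ along $C=\mathbf P^1\times\{x=y=0\}$ and is smooth elsewhere. No quartic of the pencil is a fourth power. So the resolution function of [7, chapter 5] is constant along $C$, and $C$ is the first center.

The pencil has no base points. Hence after this blowing-up the total transform has relative normal crossings, and the family is equisolvable.

The number of branches of $X_t$ at a point of $C$ is the number of distinct roots of the corresponding quartic. Thus $X_0$ has a point with exactly two branches. For small $t\neq0$, the function $(x^3+tx)/(x^4+1)$ has six distinct critical values, so every point of $X_t$ has one, three or four branches. The number of branches is the rank of the top local homology group. Therefore $X_t$ is not homeomorphic to $X_0$.

## 3. PROOF OF THEOREM (2.3).

**(3.1) Proposition.** *If condition $\tau$ holds, there is a tower over $T$ such that $f$ divides a power of $f_1$ and the fibers of $f_k$ are reduced equations of the $X_k(t)$, for $k\le m$.*

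*Proof.* By general position we may assume that $f$ is monic. Let $f_1$ be the product of its distinct monic irreducible factors over the function field of $T$. Its coefficients are regular because $T$ is normal.

Since $d!$ is invertible, $f_1$ is reduced on the geometric generic fiber. So $\deg f_1$ is the first entry of $\tau$. On any fiber $f_1$ has the same zeros as $f$, and a comparison of degrees shows that it is reduced there.

The discriminant of $f_1$ therefore defines $X_2(t)$ on every fiber. Repeat the argument with this discriminant in place of $f$. The discriminant of $f_m$ is nonzero on every fiber, so it is a unit times a power of $z_n$. ∎

We extend $\tau$ to points not in general position. If $X_k(t)$ is the first hypersurface that contains its center of projection, we put $-1$ in the $k$-th and all later places. Values are ordered lexicographically.

**(3.2) Lemma.** *For a presented family over any scheme of finite type over $\mathbf Z$ or over a field, $\tau$ is lower semicontinuous.*

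*Proof.* It suffices to show that the $k$-th entry is lower semicontinuous on each locally closed set where the earlier entries are constant and nonnegative. After base change from this set to a regular scheme, the proof of 3.1 gives a form whose fibers define $X_k(t)$. The nonvanishing of its leading coefficient is an open condition, and the number of distinct roots of a monic polynomial is lower semicontinuous.

Applied to regular locally closed subsets, this shows that the entry is constructible. Applied to discrete valuation rings, it shows that the entry does not increase under specialization. ∎

**(3.3)** Assume condition $\tau$. Every ideal belonging to the family is subordinate to the tower of 3.1, so 1.5 gives the principalizations asserted in 2.3. Applying 1.5 to the ideal $(f_k)$ and the tower $f_k,\dots,f_n$ gives (ER) and, over $\mathbf C$, (TT).

Assume (ER), and let $E$ be the divisor of a simultaneous principalization of $X_k$. The cycle $E_t$ pushes forward to $X_k(t)$. Hence $\deg X_k(t)$ is the degree of $E_t$ with respect to $\Pi^*\mathcal O(1)$. This is constant because $E$ is flat and proper over $T$.

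Assume (TT). A homeomorphism of pairs preserves the irreducible components of $X_k(t)$ and, up to sign, their homology classes. So $\tau$ is constant on closed points, and hence everywhere by 3.2. ∎

## 4. STRATIFICATIONS OF HILBERT SCHEMES AND OF SPACES OF POLYNOMIALS.

**(4.1)** Let $W$ be either (i) $\mathbf P^m_{\mathbf Z}$, or (ii) a connected smooth subvariety of $\mathbf P^m_{\mathbf C}$. Let $H$ be the Hilbert scheme of the subschemes $X\subsetneq W$ with a given Hilbert polynomial. Choose $d_0\ge1$ so that the ideals of $W$ and of all these $X$ are $d_0$-regular.

A *frame* at $X$ consists of linear coordinates on $\mathbf P^m$, a basis of the forms of degree $d_0$ vanishing on $X$, and a basis of those vanishing on $W$. Let $d$ be the sum of the degrees of these forms. In case (i) we restrict $H$ to $\mathbf Z[1/D!]$, with $D=d^{2^{m-1}}$.

Define $\tau^*(X)$ to be the largest value of $\tau$ on the frames at the geometric point $X$. It does not depend on coordinates.

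**(4.2) Theorem.** *The function $\tau^*$ is lower semicontinuous and takes at most $(d+1)^{2^m}$ values. Its level sets $H_\alpha$, with reduced structure, are therefore locally closed, and $H_\alpha$ is universal for families over reduced schemes with $\tau^*=\alpha$. Consider a family classified by a morphism $T\to H_\alpha$.*

*In case (i), with $T$ regular, its ideal has a simultaneous principalization étale locally on $T$.*

*In case (ii), with $T$ a smooth variety, its ideal in $W\times T$ has a trivial simultaneous principalization Zariski locally on $T$.*

*Proof.* The frames form a Zariski locally trivial smooth bundle over $H$. Its projection is open, so semicontinuity follows from 3.2.

A maximal value contains no entry $-1$. Indeed, a linear change of $z_k,\dots,z_n$ puts $X_k$ in general position without changing the earlier entries. The bound on the number of values now follows from $\deg X_k\le d^{2^{k-1}}$.

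Over $T$, the frames with $\tau=\alpha$ form an open set meeting every fiber. It has sections étale locally, and Zariski locally in case (ii). Apply 2.3 to such a section. ∎

**(4.3) Remark.** A restriction on the characteristic is necessary. Let $p<b^m$ be a prime, and write $p=\sum_{i=1}^m a_ib^{i-1}$ with $0\le a_i<b$. Homogenize the equations
$$x_{i+1}=x_i^b\quad(1\le i<m),\qquad x_1^{a_1}\cdots x_m^{a_m}=t.$$
Their total degree $d$ is less than $2mb$, and the geometric fibers with $t\ne0$ are projectively equivalent.

Over a separable extension $K$ of $\mathbf F_p(t)$, the affine part is the point $x_1^p=t$. A simultaneous principalization would contain a divisor smooth over $K$ and mapping to this point. That is impossible, since $t$ cannot be a $p$-th power on a nonempty smooth $K$-scheme. So the exponent $2^{m-1}$ cannot be replaced by one smaller than $m$.

Following Kuo [11], two real analytic germs $F_0,F_1$ are *blow-analytically equivalent* if $F_0=F_1\circ h$, where $h$ is a germ of homeomorphism that lifts to an analytic isomorphism between real modifications. Our modifications will be the real loci of projective birational morphisms with smooth source.

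**(4.4) Theorem.** *The polynomial germs $(\mathbf R^m,0)\to(\mathbf R,0)$ of degree at most $d$ fall into finitely many blow-analytic equivalence classes.*

*Proof.* Let $T\neq\{0\}$ be an irreducible real subvariety of the space of these polynomials. By noetherian induction we may shrink $T$ freely, and we take it smooth. As in [16] and [17], we pass to the graph. Let $F$ be the homogenized polynomial, and put
$$g=F-uz_n^d,\qquad f=g\,z_1\cdots z_m.$$

Work over the ring $\mathbf R(T)[u]_{(u)}$. The form $f$ is nonzero modulo $u$, so a rational linear change makes it monic up to a unit. Let $f_1$ be its reduced part. The discriminant of $f_1$ is a power of $u$ times a form which is nonzero modulo $u$, and we continue with that form. After shrinking $T$ we obtain a tower over an open set $S\supset T\times\{0\}$, to which $(g)$ is subordinate.

Near the origin, $V(g)$ is the graph of the family, so it is identified with a neighborhood of $\{0\}\times T$ in $\mathbf A^m\times T$. By 5.7 there is a projective morphism $W'\to V(g)$, with $W'$ smooth over $T$, which is birational on each fiber of this neighborhood.

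By 7.3 and 7.4, $W'$ has local analytic trivializations over $T$ that preserve $u$ and the real points, and descend to $V(g)$. By 5.7 they preserve the zero set of each original coordinate $z_1,\dots,z_m$, and hence the origin. Since $u=F_t$ on the graph, they are blow-analytic equivalences. Finally, $T(\mathbf R)$ has finitely many connected components. ∎

## 5. DESCRIPTION OF THE ALGORITHM ON PROJECTIVE SPACE.

**(5.1) Flagged spaces.** A *flagged space* is a scheme $V$ of finite type over $T$ with *boundary variables* $s_1,\dots,s_r\in\mathcal O(V)$, an action of a split torus $G$ scaling them, and an invariant atlas of the following kind.

A chart is a chain
$$U_1\to U_2\to\dots\to U_{n+1}\to\mathbf A^r_T,$$
in which $U_1$ is étale over $V$, the last arrow is étale, and the composite is given by the $s_i$. It comes with functions $y_j$ on $U_j$ making $U_j$ étale over $U_{j+1}\times\mathbf A^1$.

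At a geometric point $x$, a chart gives regular strictly henselian rings $A_1\supset\dots\supset A_{n+1}$. Two charts must give the same rings, and their coordinates must differ by substitutions $y_j\mapsto\alpha y_j+\beta$ with $\alpha,\beta\in A_{j+1}$.

Put $s=s_1\cdots s_r$. The *boundary* is the set $s=0$, and the *interior* is its complement. A *monomial* is a unit times a product of boundary variables.

We start from $V_0=(\mathbf A^n-0)\times S$, with $G=\mathbf G_m$ and $y_j=z_j$. It has no boundary variable if $S=T$, and the single boundary variable $u$ otherwise. Its quotient is $\mathbf P^m_S$.

**(5.2) Blowings-up.** Let $C\subset V$ be closed and invariant. Suppose it is locally defined by some of the $y_j$ and $s_i$, which are given fixed positive weights. Suppose also that the ideals $J_a$, generated by the products of these variables of weight at least $a$, glue to invariant ideals on $V$. Put $J_a=\mathcal O_V$ for $a\le0$.

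Let $V'$ be $\operatorname{Spec}_V\bigoplus_{a\in\mathbf Z}J_ae^{-a}$, minus the common zeros of the terms with $a>0$. In a chart, each variable $y$ of weight $w$ is replaced by $e^wy'$, and the locus where all these $y'$ vanish is removed. Then $V'$ is flagged, with the new boundary variable $e$ and the torus $G'=G\times\mathbf G_m$.

The map $[V'/G']\to[V/G]$ is the weighted blowing-up (see [2], [19]). It is proper, it is an isomorphism away from $C$, and it is projective on coarse spaces. Stabilizers remain finite.

The blowing-up of two boundary variables, both of weight $1$, is called *toroidal*. It is a base change on $\mathbf A^r_T$.

**(5.3) The rounds.** Fix a tower and a nonzero subordinate ideal $I=(g_1,\dots,g_q)$. The letters $f_j$ and $g_i$ will also denote the transforms of these functions, which are pull-backs divided by monomials. Put
$$Z_k=V(g_1,\dots,g_q,f_1,\dots,f_k).$$
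The algorithm has rounds $k=m,\dots,1$, and round $k$ makes $Z_k$ empty. Throughout round $k$ the following holds.

$(R_k)$ *For $j\le k$, at every point, $f_j\in A_j$ is a unit times a monic polynomial in $y_j$ over $A_{j+1}$, of degree at most $D$, whose discriminant divides a power of $sf_{j+1}$. Each $g_i$ divides a power of $sf_1$. The function $f_{k+1}$ has no zero on $Z_k$.*

Clearly $(R_m)$ holds on $V_0$.

Let $x\in Z_k$. Since $D!$ is invertible, the reductions of these polynomials split over the separably closed residue fields. By Hensel's lemma and a translation of $y_j$, each $f_j$ with $j\le k$ is a unit times
$$P_j=y_j^{\nu_j}+\beta_{j2}\,y_j^{\nu_j-2}+\dots+\beta_{j\nu_j},$$
where $y_j$ and the $\beta_{jl}\in A_{j+1}$ vanish at $x$. This determines $y_j$ up to a unit. Write $\nu(x)=(\nu_1,\dots,\nu_k)$.

Put $w_j=D^{j-1}$ and $L=D!\,D^m$. Let $h(0)\in A_{k+1}$ denote the restriction of $h$ to $y_1=\dots=y_k=0$. Define
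$$\mathfrak r=\big(\beta_{jl}(0)^{L/(lw_j)},\ g_i(0)^L\big)\subset A_{k+1}.$$

Near $x$ no $\nu_j$ increases. The points of $Z_k$ with the same $\nu$ are exactly the zeros of $y_1,\dots,y_k$ and $\mathfrak r$. At those points the same coordinates and the same ideal $\mathfrak r$ serve.

**(5.4) Lemma.** *Either $\mathfrak r=0$, or a power of $\mathfrak r$ has the same integral closure as an ideal generated by monomials.*

*Proof.* Adjoin to $A_{k+1}$ a variable $\epsilon$ and henselize at $\epsilon=0$. Then adjoin all roots of invertible order of $\epsilon$ and of the boundary variables vanishing at $x$. In the resulting ring $\tilde A$, monomials may involve $\epsilon$ and fractional exponents.

We extend the inclusion of $A_{k+1}$ to local homomorphisms $\gamma:A_j\to\tilde A$, for $j=k,\dots,1$, so that $\gamma(f_j)$ is a monomial. To start, $f_{k+1}$ is a unit. If $\gamma(f_{j+1})$ is a monomial, then by 1.6(a) the polynomial $\gamma(P_j)$ splits, and the differences of its roots are monomials. Send $y_j$ to one of the roots plus $(\epsilon s)^M$, with $M$ large. Its difference with every root is then a monomial, as required. In the end, every divisor of a power of $sf_1$ is sent to a monomial.

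Now set $\epsilon$ and its roots equal to $0$. We obt a homomorphism $\sigma$ from $A_1$ to an integral extension of $A_{k+1}$. The polynomial $\sigma(P_j)$ splits, and $\sigma(y_j)$ is one of its roots. The differences of its roots, and the elements $\sigma(g_i)$, are monomials or zero.

Let $v$ be a valuation nonnegative on this extension. Let $\rho_j$ be the least value of a difference of roots of $\sigma(P_j)$, with $\rho_j=\infty$ if $\nu_j=1$. The roots add up to zero and $\nu_j$ is invertible, so $\rho_j$ is also the least value of a root. Thus
$$\rho_j=\min_l v(\sigma\beta_{jl})/l,\qquad v(\sigma y_j)\ge\rho_j.$$

Put $\theta_j=\min_{i\ge j}\rho_i/w_i$ and $\theta_{k+1}=\infty$. The element $\sigma\beta_{jl}-\beta_{jl}(0)$ lies in $(\sigma y_{j+1},\dots,\sigma y_k)$. So its value is at least $w_{j+1}\theta_{j+1}\ge lw_j\theta_{j+1}$. Hence
$$\theta_j=\min\Big(\theta_{j+1},\ \min_l\frac{v(\beta_{jl}(0))}{lw_j}\Big).$$
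Likewise $\sigma g_i-g_i(0)$ has value at least $\theta_1$. Therefore
$$v(\mathfrak r)/L=\min\big(\theta_1,v(\sigma g_1),\dots,v(\sigma g_q)\big).$$
The right side is the least value on a fixed finite set, possibly empty, of monomials with rational exponents. The valuative criterion for integral dependence finishes the proof. ∎

**(5.5) Round $k$.** Call $x\in Z_k$ *finished* if $\mathfrak r=0$ at $x$. Near such a point $Z_k$ is the set $y_1=\dots=y_k=0$, and all its points are finished. So the unfinished points form a closed set. Let $Z$ be the closed subset of it where $\nu$ is lexicographically largest.

*Step A.* Finitely many of the monomial ideals of 5.4 serve for all points of $Z$. Make them invertible by toroidal blowings-up, pulling back all functions. Afterwards $\mathfrak r$ is generated by one monomial at each point of $Z$.

*Step B.* Choose a pair $(i,c)$, with $c>0$, such that
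$$C=\{x\in Z:\ s_i(x)=0\text{ and }s_i\text{ has exponent }c\text{ in }\mathfrak r\}$$
is nonempty. This set is closed, and locally it is $y_1=\dots=y_k=s_i=0$. Blow it up with
$$y_j=e^{cw_j}y_j'\quad(j\le k),\qquad s_i=e^Ls_i'.$$
The ideals $J_a$ glue and are invariant, because the $y_j$ are unique up to units.

Both $\beta_{jl}(0)$ and $\beta_{jl}-\beta_{jl}(0)$ become divisible by $e^{clw_j}$. Hence $P_j/e^{c\nu_jw_j}$ is a monic polynomial in $y'_j$ with no term of degree $\nu_j-1$. Similarly all generators of $I$ become divisible by $e^c$. We divide $f_j$ by $e^{c\nu_jw_j}$ for $j\le k$, and we divide the generators by $e^c$. Discriminants change only by powers of $e$, so $(R_k)$ is preserved.

At a point of the new $Z_k$ over $C$, no $\nu_j$ has increased. If none has dropped, then all the $y'_j$ with $j\le k$ vanish there, because the terms of degree $\nu_j-1$ are missing. In that case $s'_i$ is a unit and the new ideal is $\mathfrak r/e^{cL}$.

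So the pair $(i,c)$ disappears and no new pair appears. After finitely many steps B the set $Z$ is empty. We return to step A with the next value of $\nu$. There are finitely many values, so eventually every point of $Z_k$ is finished.

*Step C.* Now $\nu$ is locally constant on $Z_k$. Blow up its level sets one at a time, with $y_j=e^{w_j}y_j'$ for $j\le k$, and divide as in step B with $c=1$. The common zeros of the new $P_j$ satisfy $y_1'=\dots=y_k'=0$, and this locus has been removed. Thus $Z_k$ becomes empty, and $(R_{k-1})$ holds.

The centers of steps B and C are called *marked centers of level $k$*. Their coordinates $y_{k+1},\dots,y_n$ are not altered by any later step. A toroidal center lies in an exceptional divisor, so by induction every exceptional divisor lies over a marked center.

**(5.6) Proof of 1.5(a).** After round $1$, $f_1$ is a unit along $V(I)$, so the $g_i$ are monomials there. Further toroidal blowings-up make $I$ invertible and monomial.

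When $S=T$, every center lies over the original $V(I)$. So the interior of the final stack $[V/G]$ is $\mathbf P^m_T-V(I)$. Apply 1.6(c), and let $W'$ be the resulting coarse space. It is projective over $\mathbf P^m_T$. The ideal $I\mathcal O_{W'}$ is invertible, because a root stack is faithfully flat over its coarse space. ∎

In the quotient stacks, all nonempty centers are smooth and proper over $T$, hence surjective, as condition (AE) of [7] requires.

**(5.7) Remark.** Over $u\ne0$, the interiors of the centers of steps C, taken modulo the tori, partition $V(I)$. Those of level $k$ are smooth over $T$ and have codimension $k$. So if $V(I)$ has pure codimension $k$ in every fiber, applying 1.6(c) to these centers of level $k$ gives a simultaneous resolution of the reduced fibers.

At a finished point, the homomorphism $\sigma$ of 5.4 is restriction to the center. Hence any factor of $f_1$ is, locally on such a center, a monomial or zero.

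## 6. PASSAGE TO A SMOOTH SUBVARIETY.

**(6.1)** Let $T$, $W$ and $I$ be as in 1.5(b), with $W$ of codimension $\kappa>0$. Add to $I$ the ideal $K$ of $W$, and let $V$ be the flagged space obtained in 5.6. The strict transform of $W$ may be singular along the boundary.

We repair this by blowings-up with centers in the boundary. Over a marked center of level $k$ they must not involve $y_{k+1},\dots,y_n$.

In this chapter points are closed, coordinates vanish at the point considered, and $K$ also denotes its transforms. A point $x$ is *good* if $x\notin V(K)$, or if the matrix $(\partial h/\partial y_j(x))_{h\in K,\,j\le n}$ has rank at least $\kappa$. Interior points are good.

**(6.2) The invariant.** At $x\in V(K)$ we define finite sets $\mathcal G_j$ of pairs $(h,b)$, where $h\in A_j$ vanishes at $x$ and $0<b\le1$. The set $\mathcal G_1$ consists of the generators of $K$, each paired with $1$.

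Given $\mathcal G_j$, let $a_j\in[1,\infty]$ be the least value of $\operatorname{ord}(h)/b$, the order being taken along the $y_j$-axis.

If $a_j<\infty$, choose a *distinguished* pair attaining the minimum, and let $\nu$ be its order. Translate $y_j$ so that $\partial^{\nu-1}h/\partial y_j^{\nu-1}$ is a unit times $y_j$. Expand each function in $\mathcal G_j$ as $h=\sum h_ly_j^l$, and put
$$\mathcal G_{j+1}=\{(h_l,\ b-l/a_j):\ (h,b)\in\mathcal G_j,\ l<a_jb\}.$$

If $a_j=\infty$, replace each $(h,b)$ by the pairs $(h',b)$, where $h'$ runs through generators of the ideal of all coefficients of $h$. In $A_j$ this is the ideal generated by $h$ and all its $y_j$-derivatives. That description remains valid at nearby points and after base change in the later variables.

Put $\operatorname{inv}(x)=(a_1,\dots,a_n)$. The possible numbers $b$ in $\mathcal G_j$ form a finite set determined by $a_1,\dots,a_{j-1}$. Hence the possible invariants are well ordered lexicographically.

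We reuse the letters $w_j$, $L$ and $\mathfrak r$. Let $\ell$ be the least positive integer such that all $w_j=\ell/a_j$ are integers. Put $L=\ell!$ and
$$\mathfrak r=\big(h^{L/(\ell b)}:\ (h,b)\in\mathcal G_{n+1}\big).$$

**(6.3) Arcs.** Let
$$O=\bigcup_M\mathbf C[[\epsilon^{1/M}]]\ \subset\ \tilde O=\bigcup_M\mathbf C[[\lambda,\epsilon^{1/M}]].$$
Let $v$ be the order in $\epsilon$, and let $\bar v\ge v$ be the order after setting $\lambda=0$. An *arc* is a local $\mathbf C$-homomorphism $\gamma:A_j\to\tilde O$. Put
$$\omega_j(\gamma)=\min_{(h,b)\in\mathcal G_j}v(\gamma h)/b,$$
and define $\bar\omega_j$ in the same way from $\bar v$.

Fix an arc on $A_{j+1}$. Its extensions to $A_j$ are given by the values $\eta$ of $y_j$ in the maximal ideal. Suppose that $a_j<\infty$, and let $\rho>0$ be rational. If $v(\eta)\ge\rho$ and $\omega_{j+1}\ge a_j\rho$, then clearly $\omega_j(\eta)\ge a_j\rho$. There is a converse.

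(6.3.1) *Let $\eta_1,\eta_2,\dots$ satisfy $v(\eta_i-\eta_{i'})=\rho$ for $i\ne i'$, and $\omega_j(\eta_i)\ge a_j\rho$ for all $i$. Then $v(\eta_i)\ge\rho$ and $\omega_{j+1}\ge a_j\rho$.*

Indeed, the lowest coefficient in $\epsilon$ of $h(\eta_1+\epsilon^\rho Y)$ is a polynomial in $Y$, so it has finitely many roots. Therefore $v(\partial^lh(\eta_1))+l\rho\ge a_jb\rho$ for all $l$. The distinguished pair, with $l=\nu-1$, gives $v(\eta_1)\ge\rho$. We may then expand at $0$ in place of $\eta_1$, which gives the second inequality.

It follows that the choices in 6.2 are immaterial. Consider arcs with values in $O$, and suppose that $\omega_j$ is independent of the choices. Then $a_j$ is the limit of $\omega_j(\eta)/v(\eta)$ as $v(\eta)\to0$.

If $a_j=\infty$, then $\omega_{j+1}=\inf_\eta\omega_j(\eta)$. If $a_j<\infty$, then by (6.3.1) the number
$$\min(a_jv(\eta),\ \omega_{j+1})\tag{6.3.2}$$
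is at least $a_j\rho$ exactly when $\omega_j\ge a_j\rho$ on the whole disc $v(y_j-\eta)\ge\rho$. Its maximum over $\eta$ is $\omega_{j+1}$.

By induction, $\operatorname{inv}(x)$, the functions (6.3.2) and the integral closure of $\mathfrak r$ are independent of the choices.

**(6.4)** Give $y_j$ the weight $cw_j$, for an integer $c\ge1$, and give positive weights to some boundary variables vanishing at $x$. These weights are *admissible* if each $(h,b)\in\mathcal G_{n+1}$ satisfies $h\in J_{c\ell b}$. By descending induction the same then holds for every $\mathcal G_j$. We transform $K$ into $K/e^{c\ell}$.

**Lemma.** *(a) Near $x$ we have $\operatorname{inv}\le\operatorname{inv}(x)$. Equality holds exactly where $\mathfrak r$ and the $y_j$ with $a_j<\infty$ vanish, and there the same sets $\mathcal G_j$ serve.*

*(b) The ideals $J_a$ of admissible weights are independent of the choices in 6.2.*

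*(c) At a point over $x$ in the blowing-up, $\operatorname{inv}\le\operatorname{inv}(x)$. If equality holds, then $y'_j=0$ there whenever $a_j<\infty$, and the new ideal is $\mathfrak r/e^{cL}$.*

*(d) For $h\in K$ we have $\partial h/\partial y_j(x)=0$ unless $a_j=1$. Points over good points are good.*

*Proof.* (a) Suppose that the first $j-1$ entries and $\mathcal G_j$ are unchanged at a nearby point. The distinguished function has order at most $\nu$ there, and order $\nu$ only if $y_j=0$. So $a_j$ does not increase. It is unchanged exactly when $\mathcal G_{j+1}$ vanishes and, if $a_j<\infty$, also $y_j$ vanishes.

(b) On an arc, let $\theta_j$ be the least ratio of value to weight among the variables of positive weight in $A_j$. Admissibility gives $\omega_{j+1}\ge c\ell\theta_{j+1}$. So, for finite $a_j$, the number $c\ell\theta_j$ is the minimum of $c\ell\theta_{j+1}$ and (6.3.2). Thus $\theta_1$ is independent of the choices. Finally, $J_a$ consists of the functions of value at least $a\theta_1$ on every arc in $O$.

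(c) Transform each pair $(h,b)$ into $(h/e^{c\ell b},b)$. Modulo $e$, a distinguished function becomes a polynomial of degree $\nu$ in $y'_j$, with unit leading coefficient and no term of degree $\nu-1$. Its order is at most $\nu$, and equals $\nu$ only where $y'_j=0$. Now argue as in (a).

(d) Modulo the maximal ideal of $A_{n+1}$, all terms of $h$ have weight at least $\ell$ for the weights $w_j$. This gives the first claim. If $a_j=1$, the derivative of $h/e^{c\ell}$ in $y'_j$ is the pull-back of $\partial h/\partial y_j$. So the rank does not drop. ∎

**(6.5) Lifting arcs.** An element of $\tilde O$ is *pure* if it is a unit times a power of $\epsilon$. Fix $k$. Let $\Gamma_j$ be the set of arcs on $A_j$ along which the boundary variables, and the $f_i$ with $j\le i\le k$, are pure. Consider the following property of a point.

$(L_k)$ *For each $j$ and each arc in $\Gamma_{j+1}$, all but finitely many elements of the maximal ideal of $O$ are reductions modulo $\lambda$ of values $\eta$ that extend the arc to one in $\Gamma_j$.*

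We call such values $\eta$ *lifts*. For $j>k$ every $\eta$ is a lift.

**(6.6) Lemma.** *Assume $(L_k)$ at $x\in V(K)$.*

*(a) We have $\omega_j=\bar\omega_j$ on $\Gamma_j$.*

*(b) If $a_j<\infty$ and $\bar\omega_{j+1}\ge a_j\rho>0$, then every lift with $\bar v(\eta)\ge\rho$ satisfies $v(\eta)\ge\rho$.*

*(c) We have $a_j=\infty$ for $j>k$. The ideal $\mathfrak r$ is zero or has the same integral closure as an ideal generated by monomials.*

*Proof.* The generators of $K$ divide a power of $sf_1$, so (a) holds for $j=1$. Assume (a) for $j$, and fix an arc in $\Gamma_{j+1}$.

Suppose first that $a_j<\infty$, and take $\rho$ as in (b). Along the arc, the distinguished function is a unit times a Weierstrass polynomial. Let $r_1,\dots,r_\nu$ be its roots in a valued extension. Every lift with $\bar v(\eta)\ge\rho$ has $\omega_j(\eta)=\bar\omega_j(\eta)\ge a_j\rho$, and so
$$\sum_l v(\eta-r_l)\ge\nu\rho.$$

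Choose lifts $\eta_i$ of $i\epsilon^\rho$ for infinitely many integers $i$. Then $v(\eta_i-\eta_{i'})\le\rho$. Hence, for each root, $v(\eta_i-r_l)>\rho$ holds for at most one $i$. So some $\eta_i$ has $v(\eta_i-r_l)\le\rho$ for all $l$, and the displayed inequality forces equality for all $l$.

Thus the roots lie in one disc $v(y_j-\eta_i)\ge\rho$. By the displayed inequality, every lift with $\bar v(\eta)\ge\rho$ lies in this disc too. Now (6.3.1) applies. It gives (b), and also $\omega_{j+1}\ge a_j\rho$. As $\rho$ was arbitrary, (a) holds for $j+1$.

Suppose next that $a_j=\infty$. Along the arc, write a nonzero function of $\mathcal G_j$ as
$$h=\epsilon^a(h_0+\epsilon^{1/M}h_1),\qquad 0\ne h_0\in\mathbf C[[\lambda,y_j]].$$
We claim that $a$ is the infimum of $v(h(\eta))$ over all lifts. The series $h_0$ has finitely many zeros in $\lambda\mathbf C[[\lambda]]$, with multiplicities at most some $\mu\ge1$. Take $\eta_i$ as above, with $\mu\rho<1/M$.

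If some $\eta_i|_{\epsilon=0}$ is not a zero of $h_0$, the value $a$ is attained. Otherwise two of the $\eta_i$ reduce to the same zero $r$. One of them has $v(\eta_i-r)\le\rho$, and then $v(h(\eta_i))\le a+\mu\rho$. Letting $\rho\to0$ proves the claim. Taking infima over lifts, we get
$$\omega_{j+1}=\inf\omega_j=\inf\bar\omega_j\ge\bar\omega_{j+1}.$$
This proves (a) for $j+1$.

For $j>k$, the lift $\eta=\lambda$ would contradict (b) if $a_j$ were finite.

Finally, take an arc $A_{n+1}\to O$ not contained in the boundary. Deform it by multiplying the vanishing boundary variables by factors $1+c_i\lambda$ and adding terms $c_i'\lambda$ to the other coordinates, with general constants. The result lies in $\Gamma_{n+1}$. On it $v(\mathfrak r)=v(\mathfrak m)=\bar v(\mathfrak m)$, where $\mathfrak m$ is the smallest ideal generated by monomials that contains $\mathfrak r$. By (a), $\bar v(\mathfrak r)=\bar v(\mathfrak m)$ on the original arc. The valuative criterion gives (c). ∎

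**(6.7) Lemma.** *Property $(L_k)$ holds at the points of $V_0$ where $f_{k+1}\neq0$. It also holds at every point over a marked center of level $k$, at all later stages of chapter 5 and after any further toroidal or admissible blowings-up.*

*Proof.* At the stated points of $V_0$, and on the marked center itself, $f_{k+1}$ is a unit. Along an arc of $\Gamma_{j+1}$ with $j\le k$, the function $f_j$ is then a unit times a monic polynomial with pure discriminant. By 1.6(a) its roots lie in $\tilde O$ and have pure differences.

Let $\bar\eta$ differ from the reductions of the roots. If there are no roots, it is its own lift. Otherwise choose the root $r$ for which $v(\bar\eta-\bar r)$ is largest, and put $\eta=r+\bar\eta-\bar r$. For any other root $r'$, the leading terms of $\eta-r$ and $r-r'$ cannot cancel modulo $\lambda$, by the choice of $r$. So $\eta-r'$ is pure, and $\eta$ is a lift.

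Now consider a point over a later center, with $y_j=e^wy_j'$ and $w>0$. By 5.5 and 6.6(c), $j\le k$. Fix an arc of $\Gamma_{j+1}$ upstairs, and put $\rho=wv(e)$. Since $e$ is pure, it suffices to show that a lift downstairs with $\bar v(\eta)\ge\rho$ has $v(\eta)\ge\rho$.

For an admissible blowing-up this is 6.6(b). In steps B and C, $P_j/e^{w\nu_j}$ is monic in $y_j'$ and $P_j(\eta)$ is pure. Hence $v(P_j(\eta))=\bar v(P_j(\eta))\ge\nu_j\rho$, which excludes $v(\eta)<\rho$. ∎

**(6.8) Lemma.** *A point where $\mathfrak r=0$ is good.*

*Proof.* By 6.4(a), the level set of $\operatorname{inv}$ through the point meets the interior. Its codimension is the number of finite entries. The interior is the product of a torus with an open subset of $V_0$.

Let $a_k$ be the last finite entry. By 6.6(c) and 6.7, the functions $f_1,\dots,f_k$ vanish on the interior part of the level set. Their common zeros have codimension $k$. So $a_1,\dots,a_k$ are all finite.

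For such an invariant, a distinguished function with $a_j=1$ has order one. It is the restriction of a generator of $K$ to $y_1=\dots=y_{j-1}=0$. Together with 6.4(d), this shows that the rank in 6.1 is the number of entries equal to $1$. So the rank is the same as at an interior point. ∎

**(6.9) The last round.** We divide the boundary divisors into *active* and *inactive* ones, in such a way that all points of inactive divisors are good. At first all are active. Let $Z$ be the closed set where $\operatorname{inv}$ is largest among the points of $V(K)$ on active divisors.

By 6.6 and 6.7, toroidal blowings-up make $\mathfrak r$ zero or generated by a monomial at each point of $Z$. The new divisor is declared active only if both old ones are active.

Next we blow up the following subsets of $Z$. Each is closed, and is locally defined by the $y_j$ with $a_j<\infty$ together with the boundary variables named. All the weights are admissible.

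1. The set where an active $s_i$ vanishes and has exponent $c>0$ in $\mathfrak r$. The weights are $cw_j$ for $y_j$ and $L$ for $s_i$. The new divisor is active.
2. The set where an active $s_i$ and an inactive $s_l$ vanish, and $s_l$ has exponent $c>0$ in $\mathfrak r$. The weights are $cw_j$ for $y_j$, $L$ for $s_l$, and $1$ for $s_i$. The new divisor is inactive.
3. The set where an active $s_i$ vanishes and $\mathfrak r=0$. The weights are $w_j$ for $y_j$ and $1$ for $s_i$. The new divisor is inactive.

By 6.4(d) and 6.8, inactive divisors still consist of good points.

By 6.4(c), each blowing-up removes from $Z$ the datum $(i,c)$, $(i,l,c)$ or $i$ that defined it, and $e$ does not occur in the new $\mathfrak r$. No new datum of type 1 ever arises, and types 2 and 3 create no new data at all. So, treating type 1 first, we empty $Z$ in finitely many steps. The largest invariant has then dropped.

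By well-ordering the process ends, and then every point is good. Let $\tilde W$ be the closure of the interior part of $V(K)$. It has pure codimension $\kappa$, and locally it lies in a subvariety of that codimension which is smooth over $\mathbf A^r_T$. Hence $\tilde W$ is itself smooth over $\mathbf A^r_T$. As in 5.6, applying 1.6(c) to $[\tilde W/G]$ gives a simultaneous principalization of $I\mathcal O_W$.

Over a marked center of level $k$, the coordinates $y_{k+1},\dots,y_n$ have not been altered, by 6.6(c). By 6.4(d), the equations of $\tilde W$ can be solved there for $\kappa$ of the variables $y_1,\dots,y_k$.

## 7. PROOF OF TRIVIALITY IN THEOREM (1.5).

**(7.1)** Let $T$ be a smooth affine complex variety. List the marked centers in their order as $C_1,\dots,C_N$. Let $C_{N+1}$ be the final space of 5.6, or $\tilde W$ in the situation of chapter 6. We write $G$ for the torus at any stage.

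For $h<i$, let $B_{ih}\subset C_i$ be the set of points lying over $C_h$, and let $p:B_{ih}\to C_h$ be the projection. The set $B_{ih}$ is the zero set of a product of boundary variables. If $C_h$ has level $k$, then 5.5 and 6.9 give the following property.

(7.1.1) *Local coordinates on $C_h$ are given by $y_{k+1},\dots,y_n$, coordinates on $T$, and the boundary variables that do not vanish identically. At a point of $B_{ih}$, the same functions $y_{k+1},\dots,y_n$ belong to a coordinate system on $C_i$, together with the coordinates on $T$ and the boundary variables not identically zero on $C_i$. One such system serves for all $h$.*

For a complex variety $Y$ with conjugate $\bar Y$, put $Y^\sharp=Y\times\bar Y$. We embed $Y(\mathbf C)$ in $Y^\sharp$ by $y\mapsto(y,\bar y)$. Functions regular near $Y(\mathbf C)$ restrict to real analytic functions.

If $Y$ is quasi-projective, then $Y(\mathbf C)$ has arbitrarily small affine Zariski neighborhoods in $Y^\sharp$. Indeed, it is the real locus of the Weil restriction of $Y$. The real points of any quasi-projective real variety lie in an affine open set, obtained by removing the zeros of a sum of squares of equations for its complement in a projective closure.

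**(7.2) Lemma.** *Let $\theta$ be an algebraic vector field on $T$. There are affine open sets $U_i\subset C_i^\sharp$ containing $C_i(\mathbf C)$, and algebraic vector fields $\xi_i$ on $U_i$ tangent to the first factor, all invariant under $G\times\bar G$, such that:*

*(a) $\xi_i$ lifts $\theta$ and annihilates the boundary variables;*

*(b) for $h<i$, the map $p\times\bar p$ sends $B_{ih}^\sharp\cap U_i$ into $U_h$ and carries $\xi_i$ to $\xi_h$.*

*Proof.* We use induction on $i$. The points of $B_{ih}^\sharp$ not sent into $U_h$ form a closed invariant set that misses $C_i(\mathbf C)$. Choose an affine neighborhood of $(C_i/G)(\mathbf C)$ in $(C_i/G)^\sharp$ avoiding the images of these sets. Let $U_i$ be its inverse image, which is affine.

Conditions (a) and (b) are inhomogeneous linear equations for a section of a coherent sheaf on $U_i$. It suffices to solve them in each completed local ring. The equations are equivariant, so the invariant component of any solution is again a solution.

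Use the coordinates (7.1.1). A field satisfying (a) is tangent to the components of $B_{ih}$. It also annihilates the boundary variables of $C_h$, since these pull back to products of boundary variables. So, if $C_h$ has level $k$, condition (b) says only that
$$\xi_i(y_j)=(p\times\bar p)^*\xi_h(y_j)\quad\text{on }B_{ih}^\sharp,\qquad j>k.$$
For $h<h'<i$, these prescriptions agree on $B_{ih}^\sharp\cap B_{ih'}^\sharp$, by (b) for the pair $h<h'$.

The sets $B_{ih}^\sharp$ are unions of coordinate subspaces. Functions on coordinate subspaces that agree on the intersections extend to the whole space, by inclusion and exclusion with the coordinate projections. So the required $\xi_i(y_j)$ exist. ∎

**(7.3) The flows descend.** Restricted to $C_i(\mathbf C)$, the field $\xi_i$ is real analytic and $G$-invariant. Its flow preserves each boundary variable, and hence $u$. Since $C_i/G\to S$ is proper, it exists as long as the underlying flow on $S$ does. By 7.2(b), each map $p:B_{ih}\to C_h$ commutes with the flows.

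Put $C_i^\circ=C_i-\bigcup_{h<i}B_{ih}$. It misses all exceptional divisors. Therefore the sets $C_i^\circ/G$ map injectively to $\mathbf P^m_S$, with pairwise disjoint images. The flows on them define a flow $\Psi$ on the union of these images.

Each map $C_i\to\mathbf P^m_S$ commutes with the flows. On $C_i^\circ$ this is the definition of $\Psi$, and on $B_{ih}$ it follows by induction on $i$. The map from $C_i/G$ onto its image is proper, hence a topological quotient map. So $\Psi$ is continuous on this image, jointly with the time and with any parameters.

**(7.4) The flows lift.** Let $C$ be $C_{N+1}$ or a center of a step C. Let $W'$ be the smooth variety obtained from $[C/G]$ by 1.6(c).

Consider an invariant algebraic vector field on an invariant open subset of $C$ that annihilates the boundary variables and lifts $\theta$ or $0$. Over the dual numbers it defines an automorphism of the stack and its boundary, covering an automorphism of $T$. By functoriality, this automorphism preserves the destackification sequence. So the field induces one on $W'$, tangent to the boundary.

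The field $\xi$ of 7.2 is invariant under the two tori separately. Locally on $(C/G)^\sharp$, it is therefore a combination of such fields with regular coefficients. Hence it induces a real analytic field on $W'$, tangent to the boundary. Its flow covers $\Psi$ on the dense interior, and so everywhere.

Finally, take fields $\theta_1,\dots,\theta_a$ that frame $T$ at $t$, and let $\xi^{(1)},\dots,\xi^{(a)}$ be their lifts. For small $\zeta\in\mathbf C^a$, the time-one flows of $\sum\zeta_l\xi^{(l)}$ give the maps $\Phi$ and $\Psi$ required in 1.3. This proves 1.5(b).

If the tower and the ideal are real, as in 4.4, then the construction of chapter 5 is defined over $\mathbf R$. Take the $\theta_l$ real. At each stage of 7.2, intersect $U_i$ with its conjugate and average $\xi_i$ with its conjugate. For real $\zeta$, the flows then preserve the real points. ∎
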